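\documentclass[a4paper,11pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)},ref=\roman*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{coroC}{Corollary C}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\mt}{\widetilde M}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\tw}{tw}

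\title[Bi-contact homotopies of Anosov flows]{Bi-contact homotopies of Anosov flows and orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the isotopy classes of the two contact structures supporting an oriented Anosov flow on a closed 3-manifold determine which free homotopy classes contain periodic orbits. We deduce that two Anosov flows on an atoroidal 3-manifold which are homotopic through projectively Anosov flows are orbit equivalent. This answers a question of Hozoori on these manifolds, and more generally for all transitive flows outside one exceptional family, which requires a Seifert piece.
\bigskip

\noindent{\bf Keywords:} Anosov flows, transverse foliations, bi-contact structures, Legendrian knots.
\medskip

\noindent{\bf MSC 2020:} Primary: 37D20, 57K33; Secondary: 57R30, 37D30, 53D10.
\end{abstract}

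\maketitle

\section{Introduction}

This article is about recovering an Anosov flow in dimension $3$ from contact topology. We work on a closed oriented $3$-manifold $M$, with smooth flows which are \emph{oriented}, meaning that their weak foliations are co-orientable.

The orbits of such a flow are the intersection of two transverse foliations. Mitsumatsu \cite{Mit} and Eliashberg--Thurston \cite{ET} observed that the direction of the flow is also the intersection of two transverse contact structures, a positive one $\xi_+$ and a negative one $\xi_-$. The pair is called a \emph{supporting bi-contact structure}, and it is unique up to homotopy. The flows supported by bi-contact structures form a much larger class, the \emph{projectively Anosov} flows, for which one only asks that the bundle normal to the flow has a dominated splitting. These can have sinks, sources and invariant tori, and they need not be structurally stable. Along a path of them there is no evident reason for a closed orbit to survive.

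Bowden and Massoni \cite{BoM} proved that orbit equivalent Anosov flows can be joined, up to a diffeomorphism, by a path of projectively Anosov flows. Whether the converse holds was asked by Hozoori \cite{Hoz}, and is listed as open in \cite[\S 1.4]{BoM}:

\begin{question}
Suppose that two oriented Anosov flows are homotopic through projectively Anosov flows. Must they be orbit equivalent?
\end{question}

Along such a homotopy the two contact structures change only by isotopy, by Gray's theorem. Our first result says that this is enough to control the periodic orbits. Let $\cP(\Phi)$ be the set of $\gamma\in\pi_1(M)$ such that $\gamma$ or $\gamma^{-1}$ is freely homotopic to a periodic orbit of $\Phi$, possibly traversed several times.

\begin{teoA}
Let $\Phi_0,\Phi_1$ be oriented Anosov flows on $M$, supported by $(\xi^0_+,\xi^0_-)$ and $(\xi^1_+,\xi^1_-)$. If $\xi_+^0$ is isotopic to $\xi_+^1$ and $\xi_-^0$ is isotopic to $\xi_-^1$, then $\cP(\Phi_0)=\cP(\Phi_1)$.
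\end{teoA}

There is no assumption of transitivity, and the two isotopies need not be related. One contact structure would not suffice: there are flows supported by the same negative contact structure which are not orbit equivalent, on finite covers of unit tangent bundles (see \cite{BoM}).

Barthelm\'e, Frankel and Mann \cite{BFM} showed that $\cP(\Phi)$ determines a transitive flow up to orbit equivalence and reversal of time, unless its orbit space contains a \emph{tree of scalloped regions}. This exception can only occur when the JSJ decomposition of $M$ has a Seifert piece. We use their theorem, and a second argument to recover the direction of time, to obtain:

\begin{teoB}
Let $\Phi_0,\Phi_1$ be transitive oriented Anosov flows on $M$, and assume that one of them has no tree of scalloped regions. If they are homotopic through projectively Anosov flows, then there is a homeomorphism isotopic to the identity which sends oriented orbits of $\Phi_0$ to oriented orbits of $\Phi_1$.
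\end{teoB}

Both hypotheses are automatic on atoroidal manifolds. Together with the theorem of Bowden and Massoni this gives:

\begin{coroC}
Let $M$ be atoroidal, for instance hyperbolic. Two oriented Anosov flows on $M$ are homotopic through projectively Anosov flows if and only if they are orbit equivalent by a homeomorphism isotopic to the identity.
\end{coroC}

We do not settle the question for non-transitive flows, nor when both flows have trees of scalloped regions. In those cases we only obtain the conclusion of Theorem A.

\subsection{Strategy and organization of the paper}

A closed orbit of $\Phi_0$ is Legendrian for both contact structures, and the two contact framings agree. The isotopies in Theorem A turn it into two knots $K_+$ and $K_-$, Legendrian for $\xi^1_+$ and $\xi^1_-$ respectively, which are isotopic as framed knots. We show that such a pair cannot exist in a class $\gamma\notin\cP(\Phi_1)$.

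The geometric tool has a loose analogue in the work of Fenley and Potrie \cite{FP} on pairs of transverse foliations. They \emph{push} a configuration from one leaf to nearby leaves by following the second foliation, and this lets them reproduce in dimension $3$ arguments from the theory of foliations on surfaces. We also push along leaves, using the two weak foliations. Our observation is that a push which respects both foliations lifts to a contact isotopy, for either contact structure. It can therefore be applied to Legendrian and transverse knots, and it can be iterated to cross any number of leaves. The steps are as follows.

\begin{itemize}
\item {\bf Pushing:} In the cover of $M$ associated to $\gamma$, every compact set can be moved by a contact isotopy into a region whose space of orbits is an annulus $A$ (\S\ref{s.pushing}). Over $A$, both contact structures are open subsets of the space of contact elements of $A$.

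\item {\bf Framings:} The two structures induce opposite orientations. So the bounds on twisting numbers for $K_+$ and $K_-$ go in opposite directions, and equality of the framings forces both knots to be extremal. They are then Legendrian isotopic to conormal lifts of the central circle of $A$ (\S\ref{s.cores} and \S\ref{s.proofA}).

\item {\bf Barriers:} Each extremal knot produces a wall in $A$ that the leaves cross in only one direction (\S\ref{s.barriers}). One of the two foliations gets two walls facing each other. The Poincar\'e--Bendixson theorem gives a closed leaf, hence a periodic orbit in the class of $\gamma$.

\item {\bf Direction of time:} For suitable $\gamma$ we can push into a region where the two foliations form a product. There Bennequin's inequality distinguishes $\gamma$ from $\gamma^{-1}$ (\S\ref{s.direction}).
\end{itemize}

The background on orbit spaces and contact structures is collected in \S\ref{s.background}.

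\subsection{Earlier work}

To our knowledge the question had been answered only for skew $\RR$-covered flows. Barthelm\'e and Mann, in an appendix to \cite{BaM} written with Bowden, proved that an Anosov Reeb flow is determined by its contact structure. With Marty's theorem that skew flows are Reeb flows up to orbit equivalence \cite{Mar}, this led to the result of \cite{BoM} that two positively skew flows tangent to the same positive contact structure are orbit equivalent. That approach also passes through the set $\cP(\Phi)$, which it detects by cylindrical contact homology. It relies on the flow being a Reeb flow, and this is never the case for flows which are not $\RR$-covered.

The description of the contact structures by contact elements of the orbit space goes back to Barbot \cite{Bar01}. Comparing the twisting numbers of one knot type in two opposite contact structures is familiar from rectangular diagrams, see Dynnikov--Prasolov \cite{DP}. The use of generating functions in \S\ref{s.barriers} is modelled on Colin--Ferrand--Pushkar \cite{CFP} and Chernov--Nemirovski \cite{CN}.

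\section{Anosov flows and their contact structures}\label{s.background}

Let $\Phi=(\varphi_t)$ be an oriented Anosov flow on $M$, generated by a vector field $X$. We use the same notation for lifts to covers. For $\gamma\in\pi_1(M)$ we write $M_\gamma=\mt/\langle\gamma\rangle$.

\subsection{The orbit space}\label{ss.orbitspace}

We recall some facts from \cite{Bar95,Fen94}. The space $\cO$ of orbits in $\mt$ is a smooth plane, and the projection $\pi:\mt\to\cO$ is a principal $\RR$-bundle. The weak foliations project to two transverse oriented foliations of $\cO$, called stable and unstable. They are tangent to $C^1$ vector fields $e_s$ and $e_u$, since the weak bundles are $C^1$ \cite{Has}. Each leaf is a properly embedded line, and it meets a transversal at most once. The group $\pi_1(M)$ acts on $\cO$ preserving both oriented foliations.

A non-trivial element belongs to $\cP(\Phi)$ exactly when it has a fixed point in $\cO$, and a leaf invariant under such an element contains one of its fixed points. Conversely, any non-trivial element that preserves a leaf fixes a point in it. We say that $\gamma$ is \emph{free} if it has no fixed point. By Brouwer's theorem, an orientation preserving homeomorphism of the plane with a periodic point has a fixed point. So if $\gamma$ is free, no leaf is invariant under a non-trivial power of $\gamma$.

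A \emph{half-plane} will always be the closure $H$ of one side of a leaf. We put $\wh H=\pi^{-1}(H)$, and we write $H^*$ for the union of the leaves of the other foliation which meet $\partial H$.

\begin{lemma}\label{l.complement}
Let $W\subset\cO$ be non-empty, open, connected and saturated by one of the foliations. Then $\cO\setminus W$ is a union of pairwise disjoint half-planes bounded by leaves of that foliation. Any family of disjoint half-planes bounded by leaves of one foliation is locally finite.
\end{lemma}

\begin{proof}
A leaf which separates two leaves of $W$ belongs to $W$. So if $\ell$ is a leaf in $\partial W$, then $W$ lies on one side of $\ell$, and along a transversal it contains all points close to $\ell$ on that side. The other side is a half-plane disjoint from $W$. Two such half-planes are disjoint, because the boundary of each lies in $\overline W$. Every point outside $W$ lies in one of them, as one sees by following a path from it until it first meets $\overline W$. Finally, a foliation box meets at most two members of a disjoint family.
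\end{proof}

Let $a,b\in\{+,-\}$. A path in $\cO$ is \emph{monotone of type} $(a,b)$ if it is topologically transverse to both foliations, and crosses unstable leaves in the direction of $ae_s$ and stable leaves in the direction of $be_u$. A \emph{diagonal} of $\gamma$ is a $\gamma$-invariant monotone line, oriented so that $\gamma$ translates it forward. Working in product boxes one can replace a diagonal by a smooth one of the same type, transverse to both foliations, and we always do so.

\subsection{Contact elements}\label{ss.elements}

Let $(\xi_+,\xi_-)$ support $\Phi$, with contact forms $\alpha_\pm$. Both planes are transverse to both weak bundles, and they lie in different quadrants of the normal bundle. Under $D\varphi_t$ they converge to the weak unstable bundle as $t\to+\infty$ and to the weak stable bundle as $t\to-\infty$ \cite{Mit,ET}. As $\alpha_\pm(X)=0$, the value of $\alpha_\pm$ at $v\in\mt$ is a covector at $\pi(v)$. We choose the signs so that
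\begin{equation}\label{eq.signs}
\alpha_+(e_s)>0,\qquad \alpha_+(e_u)>0,\qquad \alpha_-(e_s)>0,\qquad \alpha_-(e_u)<0 .
\end{equation}
For a surface $A$, let $ST^*A$ be the space of non-zero covectors up to positive scaling, with its canonical contact structure and the orientation that this induces. Put
\[
Q_\pm=\{p\in ST^*\cO \ :\ p(e_s)>0,\ \pm p(e_u)>0\}.
\]

\begin{lemma}\label{l.elements}
The map $j_\pm(v)=[\alpha_\pm(v)]$ is a $\pi_1(M)$-equivariant contactomorphism from $(\mt,\xi_\pm)$ onto $Q_\pm$ which sends orbits to fibers. The map $j_+$ preserves orientation and $j_-$ reverses it.
\end{lemma}

\begin{proof}
The contact condition says that along each orbit the covector turns with non-zero speed. By the convergence recalled above it sweeps out the whole open quadrant. So $j_\pm$ is a diffeomorphism onto $Q_\pm$, and by definition it pulls back the canonical structure to $\ker\alpha_\pm$. The last claim holds because $\xi_+$ is positive and $\xi_-$ is negative.
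\end{proof}

\subsection{Paths of projectively Anosov flows}\label{ss.paths}

Suppose that $X_t$ is a path of projectively Anosov vector fields generating $\Phi_0$ and $\Phi_1$ at its ends. It is supported by a path of bi-contact structures $(\xi^t_+,\xi^t_-)$ \cite{ET,Hoz,Mas}. We carry the orientations of the invariant bundles and the forms $\alpha_\pm$ along the path, so that \eqref{eq.signs} holds at both ends. This has two consequences.

\begin{enumerate}
\item[(H1)] The frames $(X,e_s,e_u)$ of the two flows define the same orientation of $M$. Indeed $\alpha_+\wedge\alpha_-$ orients the normal bundle all along the path, and it is negative on $(e_s,e_u)$.
\item[(H2)] For each sign, Gray's theorem gives a diffeomorphism isotopic to the identity which sends $\xi^0_\pm$ to $\xi^1_\pm$ and preserves co-orientations. It sends $X_0$ to a section of $\xi^1_\pm$ which is homotopic to $X_1$ through nowhere vanishing sections.
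\end{enumerate}

\section{Pushing across leaves}\label{s.pushing}

Fix a free element $\gamma$. For a $\gamma$-invariant open set $U\subset\cO$ we write $N_U=\pi^{-1}(U)/\langle\gamma\rangle\subset M_\gamma$. The quotient $\cO/\langle\gamma\rangle$ need not be Hausdorff, and we want to replace it by an annulus without losing any contact topology.

\begin{definition}
A $\gamma$-invariant open disk $U\subset\cO$ is \emph{absorbing} if $\gamma$ acts properly on it and the following holds for each of $\xi_+$ and $\xi_-$. Given compact sets $C\subset M_\gamma$ and $C_0\subset N_U$, there is a compactly supported contact isotopy of $M_\gamma$ which fixes $C_0$ pointwise and carries $C$ into $N_U$.
\end{definition}

For such a set, $U/\langle\gamma\rangle$ is an open annulus and $N_U$ is an open solid torus. If $c$ is a diagonal of $\gamma$, let $W^s(c)$ and $W^u(c)$ be the unions of the stable and of the unstable leaves that meet $c$. The aim of this section is to prove:

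\begin{prop}\label{p.absorbing}
Every free element $\gamma$ has an absorbing set. If $\gamma$ has a diagonal $c$, then $U_c=W^s(c)\cap W^u(c)$ is absorbing.
\end{prop}

We fix one of the two contact structures and identify $\mt$ with the corresponding set $Q_\pm$. Distances in $\mt$ are measured in a metric lifted from $M$.

\subsection{Pushing across one leaf}

The push itself is the obvious one. What takes some care is to keep its support close to $\wh H$ in $\mt$, which we will need in order to make it equivariant.

\begin{lemma}\label{l.onestep}
Let $H$ be a half-plane and $C\subset\mt$ a compact set with $\pi(C)\cap H\subset H^*$. Let $V\subset\cO$ be an open set containing the segments, in leaves of $H^*$, which join $\pi(C)\cap H$ to $\partial H$. For every $\delta>0$ there is a contact isotopy, with compact support in the $\delta$-neighborhood of $\wh H$, which carries $C$ off $\wh H$. Each point of $C$ either stays fixed or stays in $\pi^{-1}(V)$.
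\end{lemma}

\begin{proof}
We treat the case where $\ell=\partial H$ is a stable leaf. The other case follows by reversing time.

\smallskip\noindent{\bf A product chart.}
The segments in the statement fill a compact set. Choose a compact interval $\sigma\subset\ell$ which contains their feet in its interior, and a bounded open set $\Omega$ which contains $\sigma$ and the segments. By Kamke's theorem (see \cite{HR}), a $C^1$ foliation of the plane has a $C^1$ first integral without critical points on every bounded open set. Let $y:\Omega\to\RR$ be one for the stable foliation, vanishing on $\sigma$ and increasing towards $H$. Let $x$ be a coordinate on $\ell$, extended to be constant on unstable leaves.

Let $E$ be the union of the unstable arcs in $\Omega$ that cross the interior of $\sigma$. Then $(x,y)$ is a $C^1$ chart on $E$ in which both foliations are straight and $E\cap H=\{y\ge0\}$. It extends to a closed rectangle $\sigma\times[-\eps_0,\eps_0]$.

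\smallskip\noindent{\bf The push in $\cO$.}
Let $b>0$ be an upper bound for $y$ on $\pi(C)\cap E$. For small $\eps>0$ choose a smooth function $g:\RR\to\RR$ such that
\[
g(y)=y \ \text{ for } y\le-\eps,\qquad \frac{\eps}{4b}\le g'\le1,\qquad g(b)<0 .
\]
For $\tau\in[0,1]$ define $G_\tau(x,y)=(x,(1-\tau)y+\tau g(y))$ on $E$, and let $G_\tau$ be the identity elsewhere. If $\eps$ is small then $\pi(C)$ misses $\partial\sigma\times[-\eps,0]$. Hence $G_\tau$ is an isotopy of $C^1$ embeddings of a neighborhood of $\pi(C)$. It preserves both oriented foliations, and $G_1(\pi(C))\cap H=\emptyset$. The points of $\pi(C)$ that move remain within $O(\eps)$ of the segments in the statement, so they remain in $V$.

\smallskip\noindent{\bf The push in $\mt$.}
Write covectors as $p=p_x\,dx+p_y\,dy$ and put $\rho=|p_y/p_x|$. The lift of $G_\tau$ to covectors preserves each quadrant, and multiplies $\rho$ by at most $4b/\eps$. So there is a constant $k$, independent of $\eps$, such that the moving points of $C$ remain in the union of $\wh H$ and
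\[
R_\eps=\{v\in\mt \ :\ \pi(v)\in\sigma\times[-\eps,0],\ \rho(v)\le k/\eps\}.
\]
We claim that $R_\eps$ is within $\delta/2$ of $\wh H$ when $\eps$ is small. We may assume that $\delta$ is small too.

Take a smooth section $\Sigma$ of $\pi$ over $\sigma\times[-\eps_0,\eps_0]$. For $v\in\Sigma$, let $J^u_T(v)$ and $J^s_T(v)$ be the norms of $D\varphi_T$ on the strong unstable and strong stable directions at $v$. The contact planes are uniformly transverse to the weak bundles, so $\rho(\varphi_Tv)$ is comparable to $J^u_T(v)/J^s_T(v)$, uniformly in $v$ and $T$.

Suppose that $-\eps\le y(\pi(v))<0$. A strong unstable arc of length $O(\eps)$ joins $v$ to $\partial\wh H$. Let $T(v)$ be the first time at which its image has length $\delta/2$. As $\eps\to0$ we have $T(v)\to\infty$, and so $J^s_{T(v)}(v)\to0$, uniformly in $v$. Bounded distortion along unstable arcs gives $J^u_{T(v)}(v)\ge k'/\eps$, with $k'>0$ independent of $\eps$ and $v$. Therefore $\eps\,\rho(\varphi_{T(v)}v)\to\infty$. Since $\rho$ increases along orbits, for small $\eps$ the orbit of $v$ meets $R_\eps$ only at times $T<T(v)$. At those times it is within $\delta/2$ of $\wh H$, which proves the claim.

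\smallskip\noindent{\bf Smoothing.}
Fix such an $\eps$. Approximate $G_\tau$ in the $C^1$ topology by a smooth isotopy of embeddings, equal to the identity away from a small neighborhood of the set that moves. Its lift to covectors is a smooth contact isotopy of a neighborhood of $C$, which is $C^0$ close to the previous lift. By compactness the track of $C$ still lies in the open quadrant and has the properties established above. Multiplying the contact Hamiltonian by a cutoff function, equal to $1$ near the track of the moving points, gives the required isotopy.
\end{proof}

\subsection{Pushing out of a half-plane}

Next we remove the assumption on $C$.

\begin{lemma}\label{l.halfplane}
The conclusion of Lemma \ref{l.onestep} holds for every compact set $C\subset\mt$ and every open set $V\supset H$.
\end{lemma}

\begin{proof}
Put $\cH_0=\{H\}$. Let $\cH_{n+1}$ be the family of components of the sets $H'\setminus(H')^*$, with $H'\in\cH_n$. By Lemma \ref{l.complement}, each $\cH_n$ is a locally finite family of disjoint half-planes. They are bounded by stable or by unstable leaves according to the parity of $n$. Let $Z_n$ be their union. These closed sets decrease.

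We claim that $\bigcap_n Z_n=\emptyset$. A point of the intersection would lie in nested half-planes $H_n\in\cH_n$, whose boundaries are pairwise disjoint. A path from $\partial H$ to this point meets the leaves $\partial H_n$ for the first time at an increasing sequence of times, which converges. So for large $n$ the leaves $\partial H_n$ and $\partial H_{n+1}$ pass through the same product box. One is stable and the other is unstable, so they intersect. This contradiction proves the claim.

Thus $\pi(C)$ misses $Z_{n+1}$ for some $n$. Only finitely many $H'\in\cH_n$ meet $\pi(C)$, and for each of them $\pi(C)\cap H'\subset(H')^*$. Apply Lemma \ref{l.onestep} to these in turn, each time removing from $V$ the other members of $\cH_n$. The result is a compact set whose projection misses $Z_n$. Repeating this, we reach one whose projection misses $Z_0=H$.
\end{proof}

\subsection{Proof of Proposition \ref{p.absorbing}}

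We begin with a set $W$ as in Lemma \ref{l.complement} which is $\gamma$-invariant. Given compact sets $C\subset M_\gamma$ and $C_0\subset N_W$, we show how to push $C$ into $N_W$ while fixing $C_0$.

Let $H$ be a component of $\cO\setminus W$. Its boundary is not invariant under a non-trivial power of $\gamma$, so the half-spaces $\gamma^n\wh H$ are pairwise disjoint. They all lie on the same side of their boundary leaves with respect to the co-orientation. Hence a foliation box of $\mt$ meets at most one of them, and their mutual distances are bounded below. For small $\delta$, the closed $\delta$-neighborhood of $\wh H$ therefore embeds in $M_\gamma$ as a closed subset disjoint from $C_0$. The part of $C$ in this subset lifts to a compact subset of $\mt$.

Apply Lemma \ref{l.halfplane} to that lift, taking for $V$ the complement of the other components of $\cO\setminus W$. The isotopy descends to $M_\gamma$. It carries $C$ off the image of $\wh H$, and it moves no point of $C$ into the image of another half-space. By local finiteness, $C$ meets only finitely many of these images. After finitely many steps it lies in $N_W$.

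\smallskip

For the first statement it remains to find such a set $W$ which is a disk with a proper action. As $\gamma$ acts freely on the stable leaf space, it has an axis there \cite[Theorem A]{Fen03}. That is, some stable leaf $\ell$ separates $\gamma^{-1}\ell$ from $\gamma\ell$. Let $W$ be the union over $n\ge1$ of the regions between $\gamma^{-n}\ell$ and $\gamma^n\ell$. It is a saturated open disk, and the action on it is proper, with the strip between $\ell$ and $\gamma\ell$ as a fundamental domain.

\smallskip

Now let $c$ be a diagonal, parametrized by $\RR$ so that $\gamma$ acts by adding $1$. For $z\in U_c$ let $x(z)$ and $y(z)$ be the parameters at which the unstable and the stable leaf of $z$ meet $c$. Then
\begin{equation}\label{eq.chart}
(x,y):U_c\to\RR^2,\qquad \gamma(x,y)=(x+1,y+1),
\end{equation}
is a $C^1$ embedding. The stable segment from $z$ to $c$ lies in $U_c$, because the unstable leaves through its interior separate the unstable leaves of its endpoints. So the image is a union of horizontal intervals that meet the diagonal of $\RR^2$. Hence $U_c$ is a disk on which $\gamma$ acts properly.

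To push $C$ into $N_{U_c}$, first push it over $W^s(c)$ as above. Let $H$ be a component of $\cO\setminus W^u(c)$. A point of $H\cap W^s(c)$ lies on a stable leaf which meets $c$, and so meets $\partial H$. We can therefore repeat the argument for $W^u(c)$ using Lemma \ref{l.onestep} in place of Lemma \ref{l.halfplane}, with $V$ contained in $W^s(c)$. This second push keeps $C$ over $W^s(c)$, and the proof is complete. \qed

\section{Framed cores}\label{s.cores}

We need to compare framings of knots in $M_\gamma$ which come from different flows. We call a knot $K\subset M_\gamma$ a \emph{core} if it generates $\pi_1(M_\gamma)$ and $\pi_1(M_\gamma\setminus K)$ is abelian. This notion does not refer to any flow.

\begin{lemma}\label{l.orbitcore}
If $\gamma$ generates the stabilizer of a point $o\in\cO$, then the corresponding closed orbit in $M_\gamma$ is a core.
\end{lemma}

\begin{proof}
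Its complement is covered by $\pi^{-1}(\cO\setminus\{o\})$, whose fundamental group is infinite cyclic. The deck group $\langle\gamma\rangle$ acts trivially on this group, because it preserves the orientation of $\cO$. So the complement has fundamental group $\ZZ^2$.
\end{proof}

Now let $\gamma$ be free, with an absorbing set $U$, and put $A=U/\langle\gamma\rangle$. A \emph{section} is a knot in $N_U$ which projects diffeomorphically onto an essential circle of $A$. Its \emph{flow framing} is the one given by $X$. Any two sections are isotopic in $N_U$, together with their flow framings.

\begin{lemma}\label{l.cores}
A knot in $N_U$ is a core if and only if it is isotopic in $N_U$ to a section. Two framed knots in $N_U$ which are isotopic in $M_\gamma$ are isotopic in $N_U$.
\end{lemma}

\begin{proof}
Let $K\subset N_U$ be a knot. Loops and disks in $M_\gamma\setminus K$ can be pushed into $N_U$ by an ambient isotopy fixing $K$ and any other given compact subset of $N_U$. So the inclusion $N_U\setminus K\to M_\gamma\setminus K$ is an isomorphism on fundamental groups.

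In an open solid torus, a knot which generates the fundamental group has abelian complement group exactly when it is isotopic to the central circle. Indeed, in a large compact solid torus its exterior is then irreducible with fundamental group $\ZZ^2$, and so it is $\TT^2\times[0,1]$. This proves the first claim.

For the second, view the framed knots as ribbons. Push the track of the isotopy into $N_U$, fixing the initial and final ribbons.
\end{proof}

Given a framed core $K\subset M_\gamma$, move it to a section, and let $\fr_U(K)\in\ZZ$ be the number of right-handed twists of its framing relative to the flow framing. This is well defined. By Lemma \ref{l.cores} we only have to consider isotopies in $N_U$, and there the number can be read as a linking number after embedding $N_U$ in $\RR^3$.

All cores are isotopic as unoriented knots. So if $U'$ is another absorbing set for $\gamma$, possibly for another Anosov flow on $M$, then
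\begin{equation}\label{eq.constant}
\fr_U-\fr_{U'} \ \text{ is constant on framed cores.}
\end{equation}

\section{Legendrian knots and barriers}\label{s.barriers}

In this section $A$ is an open annulus. A \emph{conormal} is the Legendrian knot in $ST^*A$ formed by the covectors which annihilate an essential circle and are positive on one of its sides. Up to Legendrian isotopy there is one conormal pointing to each end of $A$. We show that these knots constrain the foliations that their fronts can cross.

\begin{prop}\label{p.barrier}
Let $e$ be a nowhere vanishing $C^1$ vector field on $A$. Let $K,K'\subset ST^*A$ be Legendrian knots such that $p(e)>0$ for all $p\in K\cup K'$. If $K$ and $K'$ are Legendrian isotopic to conormals pointing to different ends, then $e$ has a closed trajectory.
\end{prop}

The proposition will follow from the next lemma, which builds a barrier from each knot.

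\begin{lemma}\label{l.barrier}
Suppose that $K$ is Legendrian isotopic to a conormal, and that $p(e)>0$ for all $p\in K$. Then there is a closed set $B\subset A$, forward invariant under $e$, which contains a neighborhood of the end to which the conormal points and misses a neighborhood of the other end.
\end{lemma}

\begin{proof}
Identify $A$ with $\RR^2\setminus\{0\}$ so that the conormal points to infinity. Write the points of $ST^*\RR^2$ as $(z,q)$, with $q\in S^1$. The hodograph map
\[
(z,q)\mapsto\big(q,\langle z,q^\perp\rangle,\langle z,q\rangle\big)
\]
is a contactomorphism onto $J^1(S^1)$. It sends the outward conormal of the unit circle to the $1$-jet of the constant function $1$, and the fiber over $z$ to the $1$-jet of $\langle z,\cdot\rangle$.

Let $K_\tau$ be a Legendrian isotopy in $ST^*A$ from that conormal to $K_1=K$. By Chekanov's theorem \cite{Che} there is a continuous family of smooth generating functions $S_\tau:S^1\times\RR^N\to\RR$ for $K_\tau$, quadratic at infinity, such that $S_0$ is a stabilization of the constant function $1$.

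For a function $S$ quadratic at infinity, let $m(S)$ be the minimax value associated to the class of a point in $H_0(S^1)$ \cite{Vit}. It is a critical value of $S$. It is monotone in $S$, it satisfies $m(S+a)=m(S)+a$ for constants $a$, and for a stabilization of a function on $S^1$ it is the minimum of that function. Define the continuous function
\[
m_\tau(z)=m\big(S_\tau-\langle z,q\rangle\big).
\]
The critical points of $S_\tau-\langle z,q\rangle$ with critical value $0$ correspond to the points $(z,q)\in K_\tau$. So $m_\tau$ can vanish only on the front of $K_\tau$. All these fronts lie in one compact subset of $A$, and $m_0(z)=1-|z|$. By continuity in $\tau$, the function $m_1$ is positive near $0$ and negative near infinity.

Put $B=\{z\in A: m_1(z)\le0\}$. To show that $B$ is forward invariant, it is enough to take a trajectory $z(r)$ with $m_1(z(0))=0$ and prove that $m_1(z(r))<0$ for small $r>0$.

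Let $S=S_1-\langle z(0),q\rangle$, and let $\Gamma$ be the compact set of its critical points with value $0$. By hypothesis there is $\kappa>0$ such that $\langle z'(0),q\rangle>2\kappa$ on $\Gamma$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ near $\Gamma$, and with compact support in the set where this inequality holds. There is a constant $D$ such that for small $r>0$
\[
S_1-\langle z(r),q\rangle\ \le\ S+Dr(1-\chi)-\kappa r .
\]
For small $\eta\geq 0$, the critical points of $S+\eta(1-\chi)$ whose critical value is close to $0$ lie near $\Gamma$, where this function equals $S$. So $m(S+\eta(1-\chi))$ is a continuous function of $\eta$ whose values are critical values of $S$. By Sard's theorem it is constant, hence equal to $0$. Therefore $m_1(z(r))\le-\kappa r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.barrier}]
Let $B$ and $B'$ be the sets given by the lemma for $K$ and $K'$. If they intersect, then $B\cap B'$ is compact and forward invariant. If they do not, then $A\setminus(B\cup B')$ is non-empty because $A$ is connected, and it is relatively compact and backward invariant. In both cases the Poincar\'e--Bendixson theorem gives a closed trajectory.
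\end{proof}

\section{Invariance of the periodic classes}\label{s.proofA}

Here we prove Theorem A. To recognize conormals we use the classification of linear Legendrian curves in $\TT^3=ST^*\TT^2$.

Let $K\subset ST^*\TT^2$ be a Legendrian knot which is smoothly isotopic to a linear curve of class $(1,0,w)$, where the last coordinate is the fiber. That curve lies in the torus formed by the fibers over a circle $\{y=\mathrm{const}\}$. Let $\tw(K)$ be the twisting of the contact framing relative to the framing given by this torus.

\begin{theorem}[Kanda \cite{Kan}, Ghiggini \cite{Ghi}]\label{t.KG}
One has $\tw(K)\le-|w|$. If $w=0$ and $\tw(K)=0$, then $K$ is Legendrian isotopic to one of the two conormal lifts of the circle $\{y=\mathrm{const}\}$.
\end{theorem}

The same statement holds in $ST^*A$ for an open annulus $A=S^1\times\RR$. Indeed, any compact subset of $A$ embeds in a torus covered by $A$, and Legendrian isotopies lift to the cover. (The case $w=0$ is also the classification of helix links in \cite{DG}.)

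\begin{prop}\label{p.nopair}
Let $\gamma$ be free for $\Phi$. Let $K_+$ and $K_-$ be cores of $M_\gamma$ which are Legendrian for $\xi_+$ and $\xi_-$ respectively. Then, with their contact framings, they are not isotopic as framed knots.
\end{prop}

\begin{proof}
Suppose that they are. Let $U$ be an absorbing set and $A=U/\langle\gamma\rangle$. The two knots have the same framing number $n=\fr_U(K_\pm)$. Pushing each of them for its own contact structure, we may assume that both lie in $N_U$.

By Lemma \ref{l.elements} we get Legendrian knots $L_\pm=j_\pm(K_\pm)$ in $ST^*A$. By Lemma \ref{l.cores} they are smoothly isotopic to sections over an essential circle, hence to linear curves of classes $(1,0,w_\pm)$. The flow framing of a section is the framing given by the torus of fibers which contains it. Since $j_+$ preserves orientation and $j_-$ reverses it, Theorem \ref{t.KG} gives
\[
n=\tw(L_+)\le-|w_+|,\qquad -n=\tw(L_-)\le-|w_-| .
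\]
So $n=w_+=w_-=0$, and both knots are Legendrian isotopic to conormals.

The two foliations descend to $A$, and we use $e_s,e_u$ also for positive $C^1$ vector fields tangent to them there. There are two cases.

If the two conormals point to different ends, apply Proposition \ref{p.barrier} to $e_s$. This is allowed because $p(e_s)>0$ on both $Q_+$ and $Q_-$.

If they point to the same end, replace $L_-$ by its image under $p\mapsto-p$. The new knot is Legendrian isotopic to the conormal pointing to the other end, and $p(e_u)>0$ on it. Now apply Proposition \ref{p.barrier} to $e_u$.

In both cases one of the foliations has a closed leaf in $A$. Leaves in $\cO$ are lines, so it lifts to a leaf invariant under a non-trivial power of $\gamma$. This is impossible since $\gamma$ is free.
\end{proof}

\begin{proof}[Proof of Theorem A]
By symmetry it is enough to show that $\cP(\Phi_0)\subset\cP(\Phi_1)$. Every element of $\cP(\Phi_0)$ is a power of an element $\gamma$ which generates the stabilizer of a point in the orbit space of $\Phi_0$. We show that such a $\gamma$ is not free for $\Phi_1$.

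Let $K\subset M_\gamma$ be the corresponding closed orbit. It is a core by Lemma \ref{l.orbitcore}, and it is Legendrian for both $\xi^0_+$ and $\xi^0_-$. These plane fields are transverse along $K$, so they define the same framing.

By Gray's theorem there are ambient isotopies of $M$ taking $\xi^0_\pm$ to $\xi^1_\pm$. Lift them to $M_\gamma$. They carry $K$ to cores $K_\pm$ which are Legendrian for $\xi^1_\pm$. With their contact framings, both are isotopic to the framed knot $K$. By Proposition \ref{p.nopair}, $\gamma$ is not free for $\Phi_1$.
\end{proof}

\section{The direction of time and orbit equivalence}\label{s.direction}

A flow and its reverse are supported by the same contact structures, so Theorem A cannot tell them apart. In this section we use the co-orientations and the vector field $X$ to do so, and then we prove Theorem B and Corollary C. The main step is the following statement.

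\begin{prop}\label{p.direction}
Let $\Phi_0,\Phi_1$ be homotopic through projectively Anosov flows, with the orientations of \S\ref{ss.paths}. Let $\gamma$ be free for both flows. If $\gamma$ has a diagonal of type $(a,b)$ for $\Phi_0$, then it has no diagonal of type $(-a,-b)$ for $\Phi_1$.
\end{prop}

\subsection{Transverse cores}

An oriented knot which is positively transverse to $\xi_+$ is framed by $X$, since $X$ is a section of $\xi_+$. We always use this framing. Contact isotopies preserve the isotopy class of the resulting framed knot.

\begin{lemma}\label{l.bennequin}
Let $\gamma$ be free, with a diagonal $c$ of type $(+,+)$, and let $U=U_c$.
\begin{enumerate}
\item There is a positively transverse core $T$ representing $\gamma$ with $\fr_U(T)=0$.
\item Every positively transverse core $T'$ representing $\gamma^{-1}$ has $\fr_U(T')\le-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
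The covectors of $Q_+$ are positive on the tangent of $c$. So any section over $c/\langle\gamma\rangle$ proves (i).

For (ii), push $T'$ into $N_U$. In the chart \eqref{eq.chart}, a covector of $Q_+$ is a positive multiple of $(1-u)\,dx+u\,dy$ with $0<u<1$. Put $\theta=x\in\RR/\ZZ$ and $v=y-x$. Then $N_U$ embeds in
\[
\big(\RR/\ZZ\times\RR^2,\ \ker(d\theta+u\,dv)\big),
\]
with $X$ parallel to $\partial_u$. The chart is only $C^1$, but this does no harm. We only use a compact set containing $T'$ and an isotopy from $T'$ to a section, and over that set we replace the chart by a smooth one which is $C^1$ close to it.

Let $\theta'=\theta+uv/2$, and let $(r,\phi)$ be polar coordinates in the $(u,v)$-plane. The form becomes $d\theta'+\frac12r^2d\phi$. The map
\[
(\theta',r,\phi)\mapsto(1+\pi r^2)^{-1/2}\big(e^{2\pi i\theta'},\sqrt{\pi}\,re^{i\phi}\big)
\]
is a contact embedding into the standard $S^3\subset\mathbb C^2$. It sends the circle $T_0=\{r=0\}$ to a Hopf circle, which has self-linking number $-1$. The framing of $T_0$ by $\partial_u$ is its Seifert framing. Hence $T'$ is an unknot in $S^3$, and $\fr_U(T')$ is its framing number relative to the Seifert framing.

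The self-linking number of a transverse knot is the framing number of a global non-vanishing section $Y$ of the standard contact structure. Along $T_0$, the section $Y$ thus winds $-1$ times relative to $\partial_u$. As $T'$ is homologous to $-T_0$ in the solid torus, $Y$ winds $+1$ times along $T'$. So the self-linking number of $T'$ is $\fr_U(T')+1$. By Bennequin's inequality \cite{Ben}, this is at most $-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.direction}]
Replacing $\gamma$ by $\gamma^{-1}$ changes both signs. Reversing the orientation of $M$ and that of $e_u$ exchanges the roles of $\xi_+$ and $\xi_-$, and changes the second sign. So we may assume that $(a,b)=(+,+)$.

Suppose that the conclusion fails. Then $\gamma$ has a diagonal of type $(+,+)$ for $\Phi_0$, and $\gamma^{-1}$ has one for $\Phi_1$. Let $U_0,U_1$ be the associated absorbing sets. Let $T_0,T_1$ be the cores given by Lemma \ref{l.bennequin}(i), which represent $\gamma$ and $\gamma^{-1}$ and satisfy $\fr_{U_0}(T_0)=\fr_{U_1}(T_1)=0$.

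By (H2), the framed knot $T_1$ is isotopic to a core which is positively transverse to $\xi^0_+$ and framed by $X_0$. Lemma \ref{l.bennequin}(ii) gives $\fr_{U_0}(T_1)\le-2$. In the same way $\fr_{U_1}(T_0)\le-2$. So $\fr_{U_0}-\fr_{U_1}$ is negative on $T_1$ and positive on $T_0$, contradicting \eqref{eq.constant}.
\end{proof}

\subsection{Finding free elements with diagonals}

We recall some more facts from \cite{Bar95,Fen94}. An $\RR$-covered Anosov flow is either skew or orbit equivalent to a suspension. An oriented skew flow is orbit equivalent to its reverse by a homeomorphism isotopic to the identity.

A \emph{lozenge} is an open product region of $\cO$ bounded by four half-leaves issuing from two \emph{corners} $z_1,z_2$. The corners are joined by a monotone path, and the stable leaf of each corner is disjoint from the unstable leaf of the other. If the flow is not $\RR$-covered then there are two lozenges which share a side \cite{Fen98}. They occupy adjacent quadrants at their common corner. So all four types occur among monotone paths joining the corners of a lozenge.

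\begin{lemma}\label{l.existence}
Let $\Phi$ be transitive and not skew. For each type $(a,b)$ there is a free element with a diagonal of that type.
\end{lemma}

\begin{proof}
For a suspension, the group $\ZZ^2$ of the fiber acts on $\cO=\RR^2$ as a lattice of translations. It has elements in every open quadrant.

Otherwise, take a monotone path of type $(a,b)$ from one corner $z_1$ of a lozenge to the other corner $z_2$. Extend it a little at both ends, keeping it monotone. Each new endpoint can be chosen freely in an open set. By transitivity we can arrange that the final point is the image of the initial point under some $\gamma\in\pi_1(M)$. The translates of the path then form a diagonal $c$ of $\gamma$, of type $(a,b)$.

Suppose that $\gamma$ has a fixed point. It preserves no leaf that meets $c$, so the fixed point lies in a component $H$ of $\cO\setminus W^s(c)$. Then $\partial H$ is invariant and contains a fixed point. Let $\ell$ be the unstable leaf of that point. It is invariant, so it is disjoint from $c$, and it enters $W^s(c)$. The parameters of $c$ whose stable leaves meet $\ell$ form a non-empty interval, invariant under translation by $1$. Hence every stable leaf through $c$ meets $\ell$.

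These leaves all reach $\ell$ in the same direction, say that of $-e_s$, since $c$ lies on one side of $\ell$. Name the corners so that $z_2$ is on the positive side of the unstable leaf of $z_1$. The leaf $\ell$ is on its negative side. So the stable leaf of $z_2$ crosses the unstable leaf of $z_1$ on its way to $\ell$, which is impossible for the corners of a lozenge. The direction $+e_s$ is symmetric. Therefore $\gamma$ is free.
\end{proof}

\subsection{Proof of Theorem B and Corollary C}

The classification result that we use is the following.

\begin{theorem}[Barthelm\'e--Frankel--Mann \cite{BFM}]\label{t.BFM}
Let $\Phi_0,\Phi_1$ be transitive Anosov flows on a closed $3$-manifold, one of which has no tree of scalloped regions. If $\cP(\Phi_0)=\cP(\Phi_1)$, then there is a homeomorphism isotopic to the identity which sends orbits of $\Phi_0$ to orbits of $\Phi_1$, possibly reversing their direction.
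\end{theorem}

\begin{proof}[Proof of Theorem B]
By (H2) and Theorem A we have $\cP(\Phi_0)=\cP(\Phi_1)$. Let $h$ be the homeomorphism given by Theorem \ref{t.BFM}. If it preserves the direction of orbits, we are done. If it reverses the direction and $\Phi_0$ is skew, we compose it with the equivalence between $\Phi_0$ and its reverse. We show that the remaining case does not occur.

Assume then that $h$ reverses the direction and that $\Phi_0$ is not skew. The map $h$ induces a $\pi_1(M)$-equivariant homeomorphism between the orbit spaces, which exchanges the stable and unstable foliations. It sends the orientation $e_s$ to $\epsilon e_u$ and the orientation $e_u$ to $\epsilon' e_s$, for some signs $\epsilon,\epsilon'$. Since $h$ preserves the orientation of $M$, property (H1) shows that $(-X,\epsilon e_u,\epsilon' e_s)$ and $(X,e_s,e_u)$ define the same orientation. Hence $\epsilon=\epsilon'$.

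A diagonal of type $(a,b)$ for $\Phi_0$ is therefore sent to one of type $(\epsilon b,\epsilon a)$ for $\Phi_1$. Choose $(a,b)$ with $b=-\epsilon a$, so that the image has type $(-a,-b)$. By Lemma \ref{l.existence} there is an element which is free for $\Phi_0$ and has a diagonal of type $(a,b)$. By equivariance it is also free for $\Phi_1$, where it has a diagonal of type $(-a,-b)$. This contradicts Proposition \ref{p.direction}.
\end{proof}

\begin{proof}[Proof of Corollary C]
On an atoroidal manifold every Anosov flow is transitive \cite{Bru}, and no flow has a tree of scalloped regions \cite{BFM}. So Theorem B gives one implication.

For the other, let $h$ be an orbit equivalence from $\Phi_0$ to $\Phi_1$ which is isotopic to the identity. Bowden and Massoni \cite{BoM} prove that there is a diffeomorphism $h'$, isotopic to $h$, such that $h'_*\Phi_0$ is homotopic to $\Phi_1$ through projectively Anosov flows. In dimension $3$ such an $h'$ is smoothly isotopic to the identity. The isotopy joins $\Phi_0$ to $h'_*\Phi_0$ through Anosov flows.
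\end{proof}

The hypotheses on the flows in Theorem B are used only in Theorem \ref{t.BFM} and Lemma \ref{l.existence}. There are flows with trees of scalloped regions which have the same periodic classes and are not orbit equivalent \cite{BFeM}. On the other hand, Proposition \ref{p.direction} shows that a bi-contact homotopy also retains information about elements which are not periodic. So we ask:

\begin{question}
Do the diagonals of free elements, together with $\cP(\Phi)$, determine an oriented Anosov flow in the cases not covered by Theorem \ref{t.BFM}?
\end{question}

\end{document}
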